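# A Shafarevich theorem over $\overline{\mathbb Q}$ for genus two curves with complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite set $S$ of primes, only finitely many genus two curves over $\overline{\mathbb Q}$ have CM Jacobian and good reduction outside $S$. No restriction is placed on the field of definition, the CM algebra or the order. In fact, the discriminant of the order is bounded by a fixed power of the product of the bad primes. This proves a conjecture of Habegger and Pazuki and answers their further finiteness questions in genus two. We also prove, effectively, that only finitely many pairs of singular moduli differ by an $S$-unit.

## 1. Introduction

Let $A$ be a principally polarized abelian surface over $\overline{\mathbb Q}\subset\mathbb C$ with complex multiplication, not necessarily simple. Let $\mathcal O$ be the centre of $\operatorname{End}(A)$ and put $\Delta=|\operatorname{disc}\mathcal O|$. Let $h=h(A)$ be the stable Faltings height, and put $h^+=\max(h,3)$.

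If $A=\operatorname{Jac}(C)$, then $A$ has good reduction everywhere, but $C$ need not. Let $N(C)$ be the product of the rational primes lying below a place where the stable model of $C$ is singular.

### Previous results

The bad primes are known to be small in terms of $\Delta$. Goren and Lauter [GL] proved this for primitive quartic CM fields. Lorenzo García, Ritzenthaler and Rodríguez Villegas [LRR] proved $p\le\Delta/4$ when $A$ is the square of an elliptic curve with CM by a maximal order, and gave an algorithm for the exponents.

This paper concerns the converse: how much bad reduction must occur? The best result known to me is that of Habegger and Pazuki [HP]. They fix a real quadratic field $F_0$. They prove finiteness for curves with $N(C)=1$ whose endomorphism ring is the *maximal* order of a *cyclic* quartic field containing $F_0$. Frey, Le Fourn and Lorenzo García [FLL] made this explicit under GRH.

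Habegger and Pazuki conjecture finiteness for all orders containing $\mathcal O_{F_0}$. They also ask whether $F_0$ may vary, and whether bad reduction may be allowed above a finite set $S$.

### New results

**Theorem A.** *There are absolute constants $c_1,c_2$ such that every genus two curve $C/\overline{\mathbb Q}$ with CM Jacobian satisfies*
$$\Delta\le c_1N(C)^{c_2},\qquad h\le c_2\log 2N(C).$$
*In particular, for every finite set $S$ of primes, only finitely many such curves have good reduction outside $S$.*

Write $\mathbb E$ for the average over $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$-conjugates, and fix embeddings $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. The stable model of $C$ over $\overline{\mathbb Z}_p$ is either smooth or has one node $xy=u$ joining two elliptic curves. Put $t_p=0$ or $t_p=v_p(u)$ respectively, and
$$\delta_p=\mathbb E(t_p)\log p,\qquad \delta=\sum_p\delta_p .$$
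Thus $12t_p$ is the normalized valuation of the discriminant studied in [LRR].

**Theorem B.** *With absolute implied constants:*

1. *$\log\Delta\ll h^+$.*
2. *$\delta_p\ll\log p+\log h^+$ for every prime $p$.*
3. *$h^+\ll\delta+1$. For simple $A$ one has $\delta=(5+o(1))h$ as $\Delta\to\infty$.*
4. *If $A$ is isogenous to the square of a CM elliptic curve, then $N(C)>1$, without exception.*

The method also applies to singular moduli. These are never units (Bilu–Habegger–Kühne [BHK]), and neither are their differences (Li [Li]). For *fixed* $j_2$, Herrero, Menares and Rivera-Letelier [HMR] showed that $j_1-j_2$ is an $S$-unit for only finitely many $j_1$. Their proof is ineffective, and Campagna [Ca] made special cases effective.

**Theorem C.** *Let $j_1\ne j_2$ be singular moduli of discriminants $d_1,d_2$, and let $N$ be the product of the primes dividing the norm of $j_1-j_2$. Then $\max(|d_1|,|d_2|)\le c_3N^{c_4}$, with effectively computable absolute constants.*

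I do not compute the constants, and I do not list the curves with $N(C)=1$.

### Method

As in [HP], we decompose $h$ into local terms using the Siegel modular form $\chi_{10}$. We replace their equidistribution input by a uniform non-divergence estimate for CM torus orbits (Theorem 2.1), which applies at every place.

That estimate has the shape of the Kleinbock–Margulis estimate. Its proof uses the incoherent Eisenstein series of Gross–Zagier and Kudla at a small positive parameter. The use of positivity was suggested by [Li] and by the Cohn–Elkies method.

The cusp is handled by a sieve in §5. Squares of elliptic curves are handled by Arakelov theory in §6.

## 2. Non-divergence of CM torus orbits

### 2.1. Preliminaries

Let $E$ be a CM field of bounded degree, with real subfield $F$ and absolute discriminant $d_E$. Let $\chi$ be the quadratic character of $E/F$. Let $L(s)=L(s,\chi)$, with completion $\xi(s)$, and put $H_E=\log d_E+|L'/L(1)|$. We need three standard facts:
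$$H_E\asymp 1+\xi'/\xi(1),\tag{2.1}$$
$$L(s)>0\quad\text{for }0\le s\le c/H_E,\tag{2.2}$$
$$L(1+s)\ll(1+sH_E)L(1)\quad\text{for }0\le s\ll1/\log d_E.\tag{2.3}$$

They follow from $\xi'/\xi(\sigma)=\sum_\rho\operatorname{Re}(\sigma-\rho)^{-1}$. Pairing $\rho$ with $1-\bar\rho$ gives $\xi'/\xi(1)\gg\xi'/\xi(2)\ge\frac14\log d_E-O(1)$, which yields (2.1). A real zero $\beta$ of $\xi$ has $1/\beta,\,1/(1-\beta)\le\xi'/\xi(1)$, and $L(0)>0$. This yields (2.2). At most one zero $\beta$ lies within $c/\log d_E$ of $1$, and it is real [St]. Hence $L'/L(\sigma)=(\sigma-\beta)^{-1}+O(\log d_E)$ for $\sigma\ge1$, the first term being omitted if there is no such zero. Integration gives (2.3).

Let $T=E^1$ be the norm one torus over $\mathbb Q$. Give $[T]=T(\mathbb Q)\backslash T(\mathbb A)$ its Haar probability measure. Factor the Tamagawa measures of $\mathbb A_E$ and $\mathbb A_F$ into local measures. For a Schwartz function $\phi=\otimes\phi_v$ on $\mathbb A_E$, let $\rho_v$ be the density of the push-forward of $\phi_v\,dx$ under the norm. Siegel's formula states that, for $\alpha\in F^\times$,
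$$R_\phi(\alpha):=\int_{[T]}\sum_{x\bar x=\alpha}\phi(g^{-1}x)\,dg=\frac{\rho_\infty(\alpha)}{2L(1)}\prod_{v<\infty}L_v(1)\rho_v(\alpha).\tag{2.4}$$
This is unfolding, combined with the Hasse norm theorem and the Tamagawa number $2$ of $T$. For a product of two imaginary quadratic fields, the formula holds with $4$ in place of $2$.

### 2.2. The estimate

Let $V=V_0\oplus E$ be a rational vector space of dimension $n$, on which $T$ acts through the second summand. For a lattice $\Lambda\subset V$ and $g\in T(\mathbb A)$, put $g\Lambda=V\cap g_f\hat\Lambda$. Fix a $T(\mathbb R)$-invariant Euclidean norm on $V_{\mathbb R}$.

**Theorem 2.1.** *Let $f\ge1$ be an integer with $f\mathcal O_E\operatorname{pr}_E(\Lambda)\subset\Lambda$, and put $H=H_E+\log f$. Suppose that $\operatorname{covol}(\Lambda\cap V')\ge1$ for every rational subspace $E\subset V'\subset V$. Then, for all $\varepsilon>0$,*
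$$\operatorname{vol}\{g\in[T]:\ g\Lambda\text{ contains some }\lambda\notin V_0\text{ with }|\lambda|\le\varepsilon\}\ll_nH\varepsilon .$$

*Proof.* **Step 1: a test function.** The summands $V_0$ and $E$ are orthogonal, and $|x|^2=\sum_{v\mid\infty}a_v(x\bar x)_v$ on $E_{\mathbb R}$, for some $a_v>0$. For $x\in\mathbb A_E$ put
$$\phi(x)=\sum_{\lambda_0\in V_0}1_{\hat\Lambda}(\lambda_0+x_f)\,e^{-\pi|\lambda_0+x_\infty|^2}.$$
This function is nonnegative and positive definite, so $\hat\phi\ge0$. Its archimedean factor is a Gaussian. With $\mathfrak a=\mathcal O_E\operatorname{pr}_E\Lambda$, its finite factor is supported on $\hat{\mathfrak a}$ and is periodic modulo $f\hat{\mathfrak a}$.

For any lattice $\Gamma$, Minkowski's second theorem gives
$$\sum_{\gamma\in\Gamma}e^{-\pi|\gamma|^2}\asymp\#\{\gamma:|\gamma|\le\tfrac12\}\asymp\max_U\operatorname{covol}(\Gamma\cap U)^{-1},$$
where $U$ runs over rational subspaces, including $0$. The hypothesis therefore gives
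$$\hat\phi(0)=\operatorname{covol}(\Lambda\cap E)^{-1}\sum_{\lambda_0\in\operatorname{pr}_{V_0}\Lambda}e^{-\pi|\lambda_0|^2}\ll1\le\phi(0).$$

We may assume $\varepsilon\le\frac12$. Suppose $g\Lambda$ contains a vector $\lambda$ as in the statement. Then it contains the vectors $j\lambda+\lambda_0$ with $1\le j\le1/(2\varepsilon)$, $\lambda_0\in\Lambda\cap V_0$ and $|\lambda_0|\le\frac12$. These are $\gg\phi(0)/\varepsilon$ distinct vectors outside $V_0$, each of length at most $1$. So it suffices to prove
$$\sum_{\alpha:\ 0<a_v\alpha_v\le1\ \forall v\mid\infty}R_\phi(\alpha)\ll H\big(\phi(0)+\hat\phi(0)\big).\tag{2.5}$$

**Step 2: an identity.** Fix a real place $w$ of $F$. Define $q:\mathbb A_E\to\mathbb A_F$ to be the norm at each $v\ne w$, and *minus* the norm at $w$. Let $\psi$ be the standard character of $\mathbb A_F/F$. Take Fourier transforms with respect to the bilinear form of $q$, and put
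$$G_\phi(b)=\int_{\mathbb A_E}\phi(x)\psi(bq(x))\,dx .$$
For $b\in F^\times$, Weil's formula for the Fourier transform of a quadratic character [We] expresses $G_\phi(b)$ as $G_{\hat\phi}(-1/b)$ times a product of local Weil indices. For the norm form this product is $1$. Negating the form at $w$ changes one index from $\pm i$ to $\mp i$. Hence
$$G_\phi(b)=-G_{\hat\phi}(-1/b).$$

Put $\mathcal H(b)=\prod_{v<\infty}\max(1,|b|_v)\prod_{v\mid\infty}(1+b_v^2)^{1/2}$. For an idele $\kappa$ and $\operatorname{Re}s$ large, define
$$Z(s,\phi,\kappa)=\sum_{b\in F}\mathcal H(\kappa b)^{-s}G_\phi(b).$$
We have $G_\phi(0)=\hat\phi(0)$, and $\mathcal H(\kappa b)=|\kappa|\mathcal H(\kappa^{-1}b^{-1})$ for $b\ne0$. The substitution $b\mapsto-1/b$ thus gives
$$Z(s,\phi,\kappa)+|\kappa|^{-s}Z(s,\hat\phi,\kappa^{-1})=\hat\phi(0)+|\kappa|^{-s}\phi(0).\tag{2.6}$$

**Step 3: positivity.** Both $\phi$ and $\hat\phi$ are finite sums of nonnegative factorizable functions, Gaussian at infinity. For such a function, Poisson summation gives $Z=\sum_{\alpha\in F}Z_\alpha$, where $Z_\alpha=\prod_vZ_{\alpha,v}$ and
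$$Z_{\alpha,v}(s)=\int_{F_v}\mathcal H_v(\kappa_vb)^{-s}G_v(b)\psi_v(-\alpha b)\,db .$$
Since $G_v(b)\ll\max(1,|b|_v)^{-1}$, this integral converges for $\operatorname{Re}s>0$.

Outside a finite set of places, $G_v(b)$ equals $1$ for $|b|_v\le1$ and $\chi_v(b)/|b|_v$ otherwise. At those places
$$Z_{\alpha,v}(s)=L_v(1+s)^{-1}\sum_{0\le i\le v(\alpha)}(\chi(v)Nv^{-s})^i .$$
So, apart from finitely many local factors, $Z_\alpha$ equals $1/L(1+s)$ for $\alpha\ne0$, and $L(s)/L(1+s)$ for $\alpha=0$.

The finite part of $Z_\alpha$ is supported on a lattice and grows polynomially in $\alpha$. The infinite part decays rapidly, by integration by parts. Hence $\sum_\alpha Z_\alpha$ is holomorphic on $\operatorname{Re}s>0$, and (2.6) persists there.

For real $s>0$, the function $\mathcal H_v(b)^{-s}$ is the Fourier transform of a probability measure. At a finite place this follows from
$$\max(1,|b|_v)^{-s}=(1-Nv^{-s})\sum_{j\ge0}Nv^{-js}\,1_{|b|_v\le Nv^j}.\tag{2.7}$$
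At a real place the measure has density
$$\frac{\sqrt\pi}{\Gamma(s/2)}\int_0^\infty e^{-u-\pi^2t^2/u}u^{(s-3)/2}\,du .$$
Restricting to $t^2\le u\le2t^2$ shows that this density is
$$\gg s|t|^{s-1}\qquad(|t|\le2,\ s\le1).\tag{2.8}$$

Thus $Z_{\alpha,v}(s)$ is the value at $\alpha$ of the convolution of $q_*(\phi_v\,dx)$ with a probability measure, and it is nonnegative. Now fix $s=c/H$ with $c$ small. By (2.2), *every* coefficient $Z_\alpha$ of both series in (2.6) is nonnegative, including $Z_0$.

**Step 4: comparison with (2.4).** Put $\mathfrak c=N_{E/F}\mathfrak a$. Choose $\kappa$ with $\kappa_v=1/a_v$ at infinity, and with finite part generating $\mathfrak c$ times the different of $F$.

If $\alpha$ contributes to (2.5), then $\alpha\in\mathfrak c$ and
$$1\le N(\alpha\mathfrak c^{-1})\le d_F|\kappa|\ll d_E^{1/2}/\operatorname{covol}(\mathfrak a)\le d_E^{1/2}f^n .$$
Hence $|\kappa|^{-s}\ll1$. Also $(N\mathfrak n)^s\ll1$ for the integral ideal $\mathfrak n=8fd_E\alpha\mathfrak c^{-1}$.

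We claim that $Z_\alpha(s)\gg sR_\phi(\alpha)$. By linearity, we may suppose that $\phi_f$ is the indicator of a coset of $f\hat{\mathfrak a}$ in $\hat{\mathfrak a}$. We compare the local factors.

- If $v$ is finite and $v\nmid\mathfrak n$, the unramified computation gives $L_v(1+s)Z_{\alpha,v}=L_v(1)\rho_v(\alpha)$.
- If $v\mid\mathfrak n$, every element of $1+\mathfrak n_v$ is the square of a unit congruent to $1$ modulo $f$. So $\rho_v$ is constant on $\alpha+\mathfrak n_v^2\mathfrak c_v$. By (2.7), the convolving measure gives $\mathfrak n_v^2\mathfrak c_v$ mass at least $|\mathfrak n|_v^{2s}$. Since $L_v(1+s)\ge Nv^{-s}L_v(1)$, we get $L_v(1+s)Z_{\alpha,v}\ge|\mathfrak n|_v^{3s}L_v(1)\rho_v(\alpha)$.
- If $v$ is real, rescale so that $a_v=1$. Then $\rho_v(t)$ is a constant times $e^{-\pi t}1_{t>0}$, and $0<\alpha_v\le1$. For $v\ne w$, (2.8) gives $Z_{\alpha,v}\gg\rho_v(\alpha)$. At $w$ we convolve $\rho_w(-t)$ instead, and (2.8) gives $Z_{\alpha,w}\gg s\rho_w(\alpha)$.

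The claim now follows from (2.3) and (2.4). Summing over $\alpha$ and using (2.6) proves (2.5). ∎

## 3. CM surfaces and their heights

### 3.1. Set-up

Put $K=\mathcal O\otimes\mathbb Q$, with real subalgebra $K^+$. There are three types:

- **(I)** $A$ is simple and $K$ is a primitive quartic CM field.
- **(II)** $A\sim B_1\times B_2$ with non-isogenous elliptic curves $B_i$, and $K=K_1\times K_2$.
- **(III)** $A\sim B^2$ and $K$ is imaginary quadratic.

Let $M=H_1(A,\mathbb Z)$, with its unimodular symplectic form $\langle\,,\rangle$ and its Hodge norm. Let $V$ be the five-dimensional space of self-adjoint endomorphisms of $M_{\mathbb Q}$ of trace zero, with the form $\operatorname{tr}(\lambda\lambda')$. Put $V_0=V\cap\operatorname{End}^0(A)$ and $W=V_0^\perp$.

The Mumford–Tate group $G=\{g\in K^\times:g\bar g\in\mathbb G_m\}$ acts on $V$ by conjugation, with fixed space $V_0$. The transcendental part $W$ is a line over the reflex field $E$. The torus $G/\mathbb G_m\subset\mathrm{PGSp}_4=\mathrm{SO}(V)$ acts faithfully on $W$ and has dimension $\frac12\dim W$. It therefore equals $T=E^1$. The isogeny $K^1\to T$ shows that $L(s)=\zeta_K(s)/\zeta_{K^+}(s)$, and that $\log d_E\asymp\log d_K$.

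For $g\in G(\mathbb A_f)$, let $A_g=M_{\mathbb R}/gM$, with the polarization rescaled to be principal. Its isomorphism class depends only on the image of $g$ in $[T]$. The reflex norm induces the map $\mathbb A_E^\times\to T(\mathbb A)$, $x\mapsto x/\bar x$, which is surjective by Hilbert 90. So the main theorem of complex multiplication gives:

**(G)** *The conjugates of $A$ over $E$ are distributed as the $A_g$, for $g$ Haar-distributed in $[T]$.*

Thus $\mathbb E$ is an average of such torus averages. From now on put
$$H=2+\log\Delta+|L'/L(1)|,\qquad\mathfrak t=\{\mu\in\mathcal O:\bar\mu=-\mu\},\qquad|\mu|^2=\operatorname{tr}(\mu\bar\mu).$$

By Minkowski, $\mathfrak t_{\mathbb Q}$ is spanned by elements of $\mathfrak t$ of size $\Delta^{O(1)}$. The operators $\operatorname{ad}\mu$ kill $V_0$, and act on $W$ by algebraic integers that span the imaginary part of $E$. Together with their pairwise products, they span a subgroup of $\mathcal O_E$ of some index $f\le\Delta^{O(1)}$.

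Every $\operatorname{ad}\mathfrak t$-stable lattice therefore satisfies the first hypothesis of Theorem 2.1 with this $f$, and $H_E+\log f\ll H$.

### 3.2. A height bound for arbitrary orders

**Proposition 3.1.** *We have $H\ll h^+$.*

For maximal orders the argument is due to Colmez [Co]. Mocz [Mo] proved a Northcott property in CM isogeny classes. We need a uniform quantitative bound.

*Proof.* Let $k$ be a sufficiently large Galois number field, with ring of integers $R$. Write $M_k=U\oplus\bar U$, where $U$ is the sum of the $K$-eigenspaces whose characters occur in $\operatorname{Lie}A$. For a lattice $M'\subset M_{\mathbb Q}$ put
$$\eta(M')=\frac1{2[k:\mathbb Q]}\log\big[M'_R:(M'_R\cap U)\oplus(M'_R\cap\bar U)\big]\ge0 .$$
This does not depend on the choice of $k$ splitting $K$. Let $M_0=\mathcal O_KM$ and $A_0=M_{\mathbb R}/M_0$. We prove four estimates.

(a) *$h(A)-h(A_0)=\eta(M)-\eta(M_0)+O(\log\log3\Delta)$.*

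Faltings' isogeny formula for the Néron models reads
$$h(A_0)-h(A)=\tfrac12\log[M_0:M]-[k:\mathbb Q]^{-1}\log[\operatorname{Lie}\mathcal A_0:\operatorname{Lie}\mathcal A].$$
Only primes $p\mid\Delta$ contribute. At a place above $p$, consider the functorial Hodge–Tate complex over $\mathcal O_{\mathbb C_p}$,
$$0\to\operatorname{Lie}\mathcal A(1)\to M\otimes\mathcal O_{\mathbb C_p}\to\omega_{\mathcal A^\vee}\to0 .$$
Its cohomology is killed by $p^{c/(p-1)}$, with $c$ absolute ([Fa, Thm. II.1.1]; see also [SW, §4.3]). By $K$-equivariance, the first map has image in $U\otimes\mathbb C_p$.

We may therefore replace the index of Lie algebras by $[M_{0,R}\cap U:M_R\cap U]$. The cost is $O(\sum_{p\mid\Delta}\log p/p)=O(\log\log3\Delta)$. By complex conjugation, the index for $\bar U$ is the same. This gives (a).

(b) *$\eta(M_0)\le\eta(M)$ and $\eta(M_0)\ll\log d_K$.*

We have $(M'+M'')_R\cap U\supset(M'_R\cap U)+(M''_R\cap U)$, and likewise for $\bar U$. Hence
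$$\eta(M'+M'')+\eta(M'\cap M'')\le\eta(M')+\eta(M'').$$
So $\eta-\inf\eta$ is subadditive. It is also $K^\times$-invariant. It is constant on $\mathcal O_K$-lattices, because these are locally isomorphic.

Every $\mathcal O_KM'$ is a sum of at most four $K^\times$-translates of $M'$. Thus $\eta(M_0)-\inf\eta\le4(\eta(M')-\inf\eta)$ for all $M'$, and so $\eta(M_0)=\inf\eta$. The second assertion holds because $d_K$ clears the denominators of the idempotents of $K\otimes k$ relative to $\mathcal O_K\otimes R$.

(c) *$\log\Delta\ll\eta(M)$.*

Take $k$ to be the splitting field of $K$, which has degree at most $8$. Let $I$ be the index defining $\eta(M)$, and let $e$ be the projector onto $U$. Then $Ie$ and all its Galois conjugates lie in $\mathcal O\otimes R$.

In each of the three types, the conjugates of $e$ separate the characters of $K$, and they include $1-e$. So each primitive idempotent is a product of at most three of them. Therefore $\mathcal O\otimes R\supset I^3R^{\dim K}$, and $\Delta\le I^{24}$.

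(d) *$H_E\ll\max(h(A_0),1)$.*

In types II and III, $A_0$ is a product of elliptic curves with CM by maximal orders, and the Chowla–Selberg formula applies. In type I the four CM types are Galois conjugate, so the averaged Colmez formula [AGHM, YZ] computes $h(A_0)$. The result is $h(A_0)=\frac12\xi'/\xi(1)+O(1)$ in types I and II, and twice this in type III. Now use (2.1).

Combining the four estimates gives
$$H\ll H_E+\eta(M)-\eta(M_0)\ll h^++\log\log3\Delta ,$$
and the last term can be absorbed into the left side. ∎

## 4. Proximity to products of elliptic curves

Call an endomorphism a *special involution* if it is self-adjoint, has trace zero and has square $1$.

Write $V_{\mathbb R}=V_+\oplus V_-$ for the decomposition into $\mathbb C$-linear and antilinear maps. The trace form is positive definite on $V_+$ and negative definite on the plane $V_-\subset W_{\mathbb R}$. Put $|\lambda_\pm|^2=\pm\operatorname{tr}\lambda_\pm^2$.

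Let $m_\infty(A)$ be the supremum of $\log^+(1/|\lambda_-|)$ over the special involutions $\lambda$ of $M$ with $\lambda_-\ne0$.

Let $\mathcal A_n$ be the reduction modulo $p^n$ of the good model of $A$ over $\overline{\mathbb Z}_p$. Let $m_p(A)$ be the supremum of $n\log p$ over those $n$ for which $\mathcal A_n$ has a special involution not in $\operatorname{End}(A)$. Empty suprema are $0$.

**Proposition 4.1.** *We have $\mathbb E\,m_\infty\ll\log H$ and $\mathbb E\,m_p\ll\log p+\log H$.*

*Proof.* By (G), we may average over $[T]$.

**The infinite place.** Take $\Lambda=V\cap\operatorname{End}(M)$, so that $g\Lambda=V\cap\operatorname{End}(gM)$. For $\varepsilon\le1$, use the norm
$$\|\lambda\|^2=\varepsilon^{4/5}\big(|\lambda_+|^2+\varepsilon^{-2}|\lambda_-|^2\big).$$
Let $V'\supset W$ be a rational subspace. The trace form on $\Lambda\cap V'$ is integral and nondegenerate, and $V'_{\mathbb R}\supset V_-$. So the covolume of $\Lambda\cap V'$ is at least $\varepsilon^{2\dim V'/5-2}\ge1$.

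A special involution with $0<|\lambda_-|\le\varepsilon$ lies outside $V_0$ and has $\|\lambda\|\ll\varepsilon^{2/5}$. By Theorem 2.1, the probability that $m_\infty>t$ is $\ll He^{-2t/5}$. Integrating over $t$ gives the first bound.

**A finite place.** Let $n\ge2$. We first note that
$$\operatorname{End}^0(A)\cap\operatorname{End}(\mathcal A_n)=\operatorname{End}(A).\tag{4.1}$$
Indeed, suppose $u\in\operatorname{End}(A)$ is divisible by a prime $\ell$ in $\operatorname{End}(\mathcal A_n)$. Then $u$ maps $A[\ell]$ into the kernel of reduction modulo $p^2$, which is torsion-free. So $u$ is divisible by $\ell$ in $\operatorname{End}(A)$.

Let $\Lambda_n$ be the group of self-adjoint endomorphisms of $\mathcal A_n$ of trace zero. By rigidity, it is a lattice in the corresponding rational space $V^{(p)}$ of the special fibre. It is $\operatorname{ad}\mathfrak t$-stable, and the trace form on it is integral and positive definite.

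The torus $T$ acts on $V^{(p)}\supset V_0$, and $V^{(p)}\otimes\mathbb Q_\ell\subset V\otimes\mathbb Q_\ell$ for $\ell\ne p$. Since $W$ is $\mathbb Q$-irreducible, either $V^{(p)}=V_0$, or $V^{(p)}=V_0\perp W'$ with $W'\cong W$ as a representation. In the first case, (4.1) gives $m_p\le\log p$ on the whole orbit. So assume the second.

*Claim: for every rational subspace $V'\supset W'$, the Gram determinant of $\Lambda_n\cap V'$ is divisible by $p^n$.*

Work over the integers $R$ of a large finite extension of $\mathbb Q_p$. By crystalline functoriality, $\operatorname{End}(\mathcal A_n)$ acts on $D=H^1_{dR}(\mathcal A/R)$, compatibly with traces and adjoints. It preserves the Hodge filtration $\mathrm{Fil}$ modulo $p^n$.

Let $\omega$ generate the rank one module of self-adjoint maps $D/\mathrm{Fil}\to\mathrm{Fil}$. It is primitive in $\operatorname{End}(D)$, and $\omega^2=0$. The trace $\operatorname{tr}(\lambda\omega)$ lies in $p^nR$ for $\lambda\in\Lambda_n$, and it vanishes for $\lambda\in V_0$. The latter fact gives $\omega\in W'\otimes R[1/p]$.

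So $(\Lambda_n\cap V')_R+R\omega$ is an integral overlattice of the same rank. It contains a primitive vector that pairs with everything into $p^nR$. Its Gram determinant is therefore divisible by $p^n$, which proves the claim.

By the claim, Theorem 2.1 applies to $\Lambda_n$ with the norm $p^{-n/10}(\operatorname{tr}\lambda^2)^{1/2}$.

The variety $T$ is rational, so it satisfies weak approximation. Modulo any open subgroup, each class in $[T]$ therefore has a representative $g$ with $g_p=1$. The quasi-isogeny $A\to A_g$ is then prime to $p$, and it identifies $\Lambda_n(A_g)$ with $g\Lambda_n$.

By (4.1) and Theorem 2.1, the probability that $m_p\ge n\log p$ is $\ll Hp^{-n/10}$. Summing over $n$ gives the second bound. ∎

## 5. The cusp

In this section $A$ has type I or II. Call $x\in M$ *generating* if $Kx=M_{\mathbb Q}$. Let $y^\circ(A)$ be the maximum of $|x|^{-2}$ over generating $x$.

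**Proposition 5.1.** *As $\Delta\to\infty$, we have $\mathbb E\,y^\circ=o(H)$.*

### 5.1. Reduction to a sum over $\mathfrak t$

The lattice $\mathfrak t$ has rank two. Let $X$ be its covolume, let $\mu_1,\mu_2$ be a reduced basis, and write $\mu=a\mu_1+b\mu_2$. Write $\det\mu$ for the determinant of $\mu$ on $M$.

An element $\mu\in\mathfrak t$ that is invertible in $K$ generates the algebra $K$. Hence $\Delta\ll|\mu|^{12}$, and $X\le|\mu||\mu^3|$. The latter gives
$$|\mu|\gg X^{1/4}\quad\text{for invertible }\mu.\tag{5.1}$$
Some invertible $\mu$ has $|\mu|\ll X$. With §3.1, this gives $\log X\asymp\log\Delta$. Put
$$Y=(\log X)^{1/2},\qquad q=6\Delta\max(1,\det\mu_1)\le X^{O(1)},\qquad\theta=10^{-3}.$$
We have $\mathbb E\,y^\circ\le Y+\Sigma$, where $\Sigma$ is the average of $\sum|x|^{-2}$ over primitive generating $x$ with $|x|^2\le1/Y$. Since $Y=o(H)$, it remains to bound $\Sigma$.

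Put $Q_\nu(x)=\langle x,\nu x\rangle$, and define $\Phi:M\to\mathfrak t^*$ by $\Phi(x)(\nu)=Q_\nu(x)$. Rationally, $\Phi$ is the norm $K\to K^+$ followed by a linear isomorphism. We have $|\Phi(x)|\asymp|x|^2$.

Define $\alpha_\mu\in\mathfrak t^*$ by $\alpha_\mu(\nu)=\mu\wedge\nu\in\wedge^2\mathfrak t=\mathbb Z$, so that $|\alpha_\mu|=|\mu|/X$. For generating $x$, write $\Phi(x)=\ell\alpha_\mu$, where $\ell\mid q^\infty$ and $\mu$ is primitive at every $p\mid q$. This $\mu$ is invertible, because $Q_\mu(x)=0$.

We count the solutions $x$ by applying (2.4) to $K^1$, which is allowed by (G). The local factors are as follows.

**At infinity,** $\Phi$ is a constant times $(z_1,z_2)\mapsto(|z_1|^2,|z_2|^2)$ in orthonormal coordinates. Since $\mathfrak t^*$ has covolume $1/X$, the density is $\ll1/X$.

**At $p\nmid q$,** $\Phi$ is the norm $\mathcal O_p\to\mathcal O_p^+$. The local factor is
$$r_p(\mu)=L_p(1)\rho_p(\alpha_\mu)=\sum_{\mathfrak d\mid\alpha_\mu}\chi(\mathfrak d),$$
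where $\chi$ now denotes the character of $K/K^+$ and $\mathfrak d$ runs over ideals of $\mathcal O_p^+$. With $v=v_p(\det\mu)$, we have $0\le r_p\le(1+v)^2$, and $r_p=1$ if $v=0$. Moreover, $r_p(\mu)$ depends only on $\mu\bmod p^{v+1}$. Put $r=\prod_{p\nmid q}r_p$.

**At $p\mid q$,** we count only primitive $x\in M_p$. Galois conjugation multiplies the Weil pairing, and hence $\Phi$, by the cyclotomic character. This character is equidistributed in $\hat{\mathbb Z}^\times$. So we may replace $\rho_p$ by its average $\bar\rho_p$ over multiples by $\mathbb Z_p^\times$. Put
$$\beta_p(\mu)=\sum_{j\ge0}p^{-j}\bar\rho_p(p^j\alpha_\mu),\qquad\gamma_p(\mu)=\sum_{j\ge0}p^{-2j}\bar\rho_p(p^j\alpha_\mu).$$

Now sum over $\ell$, either directly or after using $|x|^{-2}\le|x|^{-4}/Y$. We obtain
$$\Sigma\ll\frac{(\log\log X)^2}{L(1)}\sum_{|\mu|\ll X}r(\mu)\min\Big(\frac1{|\mu|}\prod_{p\mid q}\beta_p(\mu),\ \frac X{Y|\mu|^2}\prod_{p\mid q}\gamma_p(\mu)\Big).\tag{5.2}$$
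Here $\mu$ is invertible and is primitive at all $p\mid q$. By (2.3),
$$\prod_{p\le X}L_p(1)\asymp L\Big(1+\frac1{\log X}\Big)\ll\frac{H\,L(1)}{\log X},\qquad\text{and so}\qquad\frac1{L(1)}\ll H\log X.\tag{5.3}$$

### 5.2. Local densities

Fix a basis of $M$. The minors of the matrix of $Q_\mu$ are binary forms in $(a,b)$. Factor the nonzero ones over $\overline{\mathbb Q}_p$ into constants times primitive integral linear forms $\ell_j$. Add the form $b$ to this list. For $\mu$ primitive at $p$, put
$$k_p(\mu)=\lceil\max_jv_p(\ell_j(\mu))\rceil\in\mathbb Z_{\ge0}\cup\{\infty\}.$$
For $k\ge1$, those $\mu$ with $k_p(\mu)\ge k$ lie in $O(1)$ sublattices of index $p^k$, each of the form $\{v_p(\ell_j)>k-1\}$.

Since $\mathfrak t$ is saturated in $\operatorname{End}(M)$, the matrices of $Q_{\mu_1}$ and $Q_{\mu_2}$ are independent modulo $p$. So the generic rank of the pencil modulo $p$ is at least $2$. This rank is attained whenever $k_p(\mu)=0$.

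If $p$ is odd and the generic rank is $2$, let $-D_p(a,b)$ be a principal $2\times2$ minor that is nonzero modulo $p$. Call $p$ a *genus prime* if $D_p$ has distinct roots in $\mathbb P^1(\overline{\mathbb F}_p)$. Put $\epsilon_p(\mu)=\big(\frac{D_p(a,b)}p\big)$ for genus primes, and $\epsilon_p=0$ for all other $p$.

**Lemma 5.2.** *Let $k=k_p(\mu)$ and $v=v_p(\det\mu)<\infty$. With absolute constants:*

*(a) $\gamma_p\le\beta_p\ll(1+v)p^{\min(k,v/6)}$.*

*(b) $\gamma_p\ll(1+k)p^{\lfloor k/2\rfloor}$.*

*(c) If $k=0$, then $\gamma_p\le1+\epsilon_p(\mu)+O(1/p)$.*

*Proof.* Absolute values in this proof are $p$-adic. Complete $\mu$ to a basis $\mu,\nu$ of $\mathfrak t_p$. Let $\varpi=dx/dQ_\mu$ be the Leray measure on the primitive zeros of $Q_\mu$ in $M_p$. Then
$$(1-1/p)\beta_p=\int\varpi,\qquad(1-1/p)\gamma_p=\int|Q_\nu|\,\varpi .$$

Suppose $p$ is odd. Diagonalize $Q_\mu=\sum d_ix_i^2$ with $1=|d_1|\ge\dots\ge|d_4|$. Put $e=v_p(d_2)$ and $\|\mu x\|=\max|d_ix_i|$. Clearly $3e\le v$. Also $e\le2k$, because some $2\times2$ minor is a primitive form.

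We have the two bounds
$$\varpi\{|x_1|=p^{-t}\}\ll p^{\lfloor e/2\rfloor}1_{2t\ge e},\qquad\varpi\{|x_1|=p^{-t},\ \|\mu x\|>p^{-t/2}\}\ll p^{-t/2}.\tag{5.4}$$
For the first, solve for $x_1$. The Jacobian factor is $p^t$. For fixed $x_3,x_4$, the coordinate $x_2$ satisfies a congruence $x_2^2\equiv c\bmod p^{2t-e}$, whose solutions have volume at most $2p^{-\lceil t-e/2\rceil}$. For the second, solve for a coordinate $x_i$ at which $|d_ix_i|$ is maximal; necessarily $i\ge2$.

Since $\|\mu x\|\ge p^{-v}$ for primitive $x$, the two bounds give (a).

Write $Q_\nu=\sum\nu_{ij}x_ix_j$. By the definition of $k$, every minor of $Q_{\mu+u\nu}$ in the fixed basis has logarithmic derivative of size at most $p^k$ at $u=0$. Hence, in any basis, the derivative of each $i\times i$ minor has size at most $p^k|d_1\cdots d_i|$.

Apply this to rows $1,\dots,i$ and columns $1,\dots,i-1,j$. The derivative is $d_1\cdots d_{i-1}\nu_{ij}$ for $j>i$, and $d_1\cdots d_i\sum_{l\le i}\nu_{ll}/d_l$ for $j=i$. So $|\nu_{ij}|\le p^k|d_i|$ whenever $i\le j$. It follows that
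$$|Q_\nu(x)|\le\min\big(1,\ p^k\|\mu x\|,\ \max(|x_1|,p^{k-e})\big).$$
Together with (5.4), this proves (b):
$$\gamma_p\ll1+\sum_{t\ge e/2}p^{\lfloor e/2\rfloor}\big(p^{-t}+p^{k-\max(k,e,t/2)}\big)\ll(1+k)p^{\lfloor k/2\rfloor}.$$

Now let $k=0$, so that $e=0$ and $|Q_\nu(x)|\le\|\mu x\|$. On each chart obtained by solving for a coordinate with $|d_ix_i|$ maximal, the measure $\|\mu x\|\varpi$ is Haar measure in the other three coordinates. If $\|\mu x\|<1$, then $p$ divides both $x_1$ and $x_2$. So this region contributes $O(1/p)$, and
$$\gamma_p\le p^{-3}\#\{x\bmod p:\ Q_\mu(x)=0,\ Q_\nu(x)\ne0\}+O(1/p).$$
The quadric has $p^3+O(p^2)$ points in rank at least $3$. In rank $2$ it has $\big(1+\big(\frac{D_p}p\big)\big)p^3+O(p^2)$ points. This proves (c), except when $D_p$ is the square of a linear form.

In that remaining case, all but $O(1)$ members of the pencil are pairs of rational hyperplanes. The sets counted above are disjoint for distinct members. So for large $p$ they cannot all have $2p^3-O(p^2)$ points. Hence some hyperplane is common to the whole pencil, and it contributes nothing to the count. This gives (c) for large $p$. For bounded $p$, (c) follows from (b).

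For $p=2$, run the argument on an overlattice of bounded index on which $Q_\mu$ is diagonal. The inequalities then hold up to absolute constants, which is all that is claimed. ∎

### 5.3. Two analytic lemmas

**Lemma 5.3.** *The product $n$ of the genus primes is $O(X)$. Fix $b$, and let $n'\mid n$ be prime to $b$, with all prime factors at most $X^{1/20}$. Let $a$ run through $l\ge X^{0.49}$ consecutive terms of a progression with difference prime to $n'$. Then the average of $\prod_{p\mid n'}\epsilon_p(a\mu_1+b\mu_2)$ differs from its mean modulo $n'$ by $O(X^{-0.03})$.*

*Proof.* We have $n^2\mid\det\mu$ for all $\mu$. If $\mu_1$ is invertible, then $0<\det\mu_1\ll X^2$. Otherwise, say $\mu_1\in K_1$. One of $\mu_2$ and $\mu_2+\mu_1$ is then invertible. Its two components have sizes $O(|\mu_1|)$ and $X/|\mu_1|$, so its determinant is again $O(X^2)$. Thus $n\ll X$.

Modulo each $p\mid n'$, the form $D_p$ is a nonconstant separable polynomial in $a$. If $n'\le X^{1/2}$, completion and Weil's bound give an error $X^{1/4+o(1)}/l$.

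Otherwise the mean modulo $n'$ is at most $X^{-1/2}$ in absolute value, and we use Heath-Brown's $q$-analogue of van der Corput's method. Write $n'=n_1n_2$ with $X^{0.3}\le n_1\le X^{0.35}$. Shift the summation index by $jn_1$ for $0\le j<l/n_1$, and apply Cauchy–Schwarz. This removes the factor of modulus $n_1$.

For $p\mid n_2$ and $p\nmid u$, the polynomial $D_p(a+u,b)D_p(a,b)$ is not a constant times a square. Indeed, a set of one or two roots is not invariant under a translation of order $p$. By Weil's bound, the correlation sum with shift $j\ne0$ is therefore
$$\ll X^{o(1)}(j,n_2)^{1/2}\big(ln_2^{-1/2}+n_2^{1/2}\big).$$
So the square of the average is $\ll X^{o(1)}(n_1/l+n_2^{-1/2}+n_2^{1/2}/l)\ll X^{-0.07}$. ∎

The next lemma is a weak form of the Erdős–Shiu bound.

**Lemma 5.4.** *Let $I$ be a set of integers of size $X^{O(1)}$, with weights $w(a)\ge0$. Suppose that every residue class modulo every $d\le X^{2\theta}$ prime to $q$ has weight $\mathcal Wd^{-1}(1+O(X^{-\theta}))$.*

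*Let $P\in\mathbb Z[a]$ have degree at most $4$ and coefficients of size $X^{O(1)}$, and be nonzero modulo every $p\nmid q$. For each such $p$, write $v=v_p(P(a))$. Let $0\le F_p(a)\le(1+v)^2$ depend only on $a\bmod p^{v+1}$, and equal $1$ if $v=0$. Then*
$$\sum_{a\in I,\ P(a)\ne0}w(a)\prod_{p\nmid q}F_p(a)\ll_\varepsilon\mathcal W(\log X)^\varepsilon\prod_{p\le X,\ p\nmid q}\int_{\mathbb Z_p}F_p .$$

*Proof.* All primes and moduli in this proof are prime to $q$. Put $u=\varepsilon'\log\log X$, $z=X^{1/u}$ and $D=X^\theta$. Since $P(a)$ has $O(u)$ prime factors above $z$, those primes contribute a factor $e^{O(u)}$.

Let $\varrho(d)$ be the density of the $a$ with $d\mid P(a)$. Then $\varrho(p^j)\ll p^{-\max(1,j/4)}$. For fixed $J$ and $B$, Rankin's trick with exponent $B/\log z$ gives
$$\sum_{d>D^{1/3},\ d\ z\text{-smooth}}\tau(d)^J\varrho(d)\ll_{B,J}e^{-B\theta u/3}(\log X)^{O_J(1)}.\tag{5.5}$$
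Taking $B$ large makes this smaller than any prescribed negative power of $\log X$.

Put $g_d=\prod_{p^j\|d}(F_p-1)1_{v_p(P)=j}$. This function has period $d^2$, is supported on $d\mid P(a)$, and satisfies $|g_d|\le\tau(d)^2$. If $m$ is the $z$-smooth part of $P(a)$, then $\prod_{p\le z}F_p=\sum_{d\mid m}g_d$.

Truncating this sum at $d\le D$ causes an error of at most $\tau(m)^31_{m>D}$. If $m>D$, split $m$ into $O(1)$ factors, each in $(D^{1/3},D]$. One of these factors $d$ satisfies $\tau(m)^3\le\tau(d)^J$ with $J=O(1)$. Hence
$$\prod_{p\le z}F_p(a)\le\sum_{d\le D}g_d(a)+\sum_{D^{1/3}<d\le D}\tau(d)^J1_{d\mid P(a)},$$
with $d$ running over $z$-smooth integers. The right side is also nonnegative when $P(a)=0$.

Sum this against $w$. By the hypothesis and (5.5), the result is $\mathcal W\big(\prod_{p\le z}\int F_p+O((\log X)^{-B'})\big)$ for any fixed $B'$.

Finally, $\int F_p\ge1-4/p$, and $p\ge5$. So the error term is negligible, and extending the product to $p\le X$ costs a factor $u^{O(1)}$. Take $\varepsilon'$ small. ∎

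### 5.4. Proof of Proposition 5.1

**Negligible terms.** Put $m(\mu)=\prod_{p\mid q}p^{k_p(\mu)}$. Let $\mu_0$ be a primitive vector on the line through $\mu$. In (5.2) we have $r(\mu)\le X^{o(1)}$, and Lemma 5.2(a) gives
$$\prod\gamma_p\le\prod\beta_p\le X^{o(1)}\min\big(m(\mu),|\mu_0|^{2/3}\big).$$
By (5.1), any single line through the origin therefore contributes at most $X^{-1/12+o(1)}$ to the sum in (5.2). We discard the line $b=0$.

Put $m=m(\mu)$ if $m(\mu)\le X$. Otherwise let $m$ be a divisor of $m(\mu)$ in $(X,qX]$. By the last display and Lemma 5.2(b),
$$\prod\beta_p\le X^{o(1)}m,\qquad\prod\gamma_p\le X^{o(1)}m^{2/3}.$$
The vector $\mu$ lies in one of $O(1)^{\omega(m)}$ lattices of index $m$. Since $m\mid q^\infty$ and $m,q\le X^{O(1)}$, there are only $X^{o(1)}$ such lattices in all.

In each of these lattices, discard the line through a shortest vector. For every $Z$, there remain $O(Z^2/(Xm))$ points of length at most $Z$.

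Use the first entry of the minimum in (5.2) for the terms with $|\mu|\le X^{1-\theta}$. They contribute at most $X^{-\theta+o(1)}$. Use the second entry for the remaining terms with $m>X^\theta$. They contribute at most $X^{-\theta/3+o(1)}$. By (5.3), everything removed so far adds $O(HX^{-\theta/4})$ to $\Sigma$.

**The remaining terms.** These have $b\ne0$, $|\mu|>X^{1-\theta}$ and $m=m(\mu)\le X^\theta$.

Let $\epsilon'_p=\epsilon_p$ if $p\le X^{1/20}$ and $p\nmid b$, and let $\epsilon'_p=0$ otherwise. Only $O(1)$ genus primes exceed $X^{1/20}$. Also, any $p\mid q$ that divides $b$ divides $m$. So Lemma 5.2 gives, for an absolute constant $c\ge1$,
$$\prod_{p\mid q}\gamma_p(\mu)\ll w(\mu)\prod_{p^k\|m}c(1+k)p^{\lfloor k/2\rfloor},\qquad w=\prod_{p\mid q,\ p\nmid m}\Big(1+\frac cp+\epsilon'_p\Big).$$

Fix one of the lattices of index $m$. Since $w\ge0$, we may now drop the conditions on primitivity and on $m(\mu)$. On this lattice, $b$ runs through $m_1\mathbb Z$ for some $m_1\mid m$. For fixed $b$, the coordinate $a$ runs through a progression of difference $m/m_1$.

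The points with $|\mu|\asymp Z$ satisfy $|a|\ll Z/|\mu_1|$. Let $I$ be this part of the progression, so that
$$|I|\asymp\frac{Zm_1}{m|\mu_1|}\gg X^{1/2-2\theta}.$$
Expand $w$ into $X^{o(1)}$ products of characters and apply Lemma 5.3. Each $\epsilon'_p$ has mean $0$ or $\pm1/p$. So the hypothesis of Lemma 5.4 holds with $\mathcal W\ll|I|(\log\log X)^{O(1)}$. We apply that lemma in two cases.

*If $\mu_1$ is invertible,* take $P=\det\mu$ and $F_p=r_p$. The mean of $r_p$ on $\mathfrak t_p$ is $L_p(1)$. Its mean on each line $b=\text{const}$ is $1+O(1/p)$, and is the same for all units $b$. Hence this mean is $L_p(1)+O(p^{-2})$ when $p\nmid b$. In this case put $\Pi(b)=\prod_{p\le X}L_p(1)$.

*If $\mu_1\in K_1$,* let $\mu'$ generate $\mathfrak t\cap K_2$, and take $P=\mu\wedge\mu'$. Let $\chi_i$ be the character of $K_i$, and put $r^{(i)}(t)=\sum_{d\mid t,\,(d,q)=1}\chi_i(d)$. Then $r(\mu)=r^{(1)}(b)\,r^{(2)}(P(a))$, and we apply the lemma to $r^{(2)}$. In this case put $\Pi(b)=r^{(1)}(b)\prod_{p\le X}L_p(1,\chi_2)$.

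In both cases,
$$\sum_{a\in I,\ P(a)\ne0}w\,r\ll|I|(\log X)^{\varepsilon}\Pi(b).$$
Moreover $\Pi(m_1b)=\Pi(b)$. Bounding the sum by its Euler product and using (5.3) gives
$$\sum_{0<|b|\ll X}\frac{\Pi(b)}{|b|}\ll\log X\prod_{p\le X}L_p(1)\ll H\,L(1).$$

Summing over dyadic $Z\gg|b||\mu_2|$ gives $\sum_ZXZ^{-2}|I|\ll m_1/(m|b|)$. Our lattice thus contributes
$$\sum_\mu\frac X{|\mu|^2}w(\mu)r(\mu)\ll\frac{H\,L(1)(\log X)^\varepsilon}m .$$
Summing over all the lattices, with their weights, costs a factor
$$\prod_{p\mid q}\Big(1+O\Big(\sum_{k\ge1}(1+k)p^{\lfloor k/2\rfloor-k}\Big)\Big)\ll(\log\log X)^{O(1)}.$$
Altogether, $\Sigma\ll H(\log X)^{2\varepsilon}/Y+HX^{-\theta/4}=o(H)$. ∎

## 6. Squares of elliptic curves

In this section, arithmetic intersection numbers are divided by the degree of the ground field. Let $\omega_a^2$ be the self-intersection of Zhang's admissible dualizing sheaf of $C$.

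Embed $j:C\to A$ using a Weierstrass point, and put $\Theta=\mathcal O(j(C))$. For a symmetric line bundle $\mathcal L$ on $A$, let $\bar{\mathcal L}$ be its rigidified extension to the abelian scheme, with the canonical metrics. We use three known results:
$$(j^*\bar\Theta)^2=\tfrac12\omega_a^2,\qquad\omega_a^2=\tfrac25(\mathbb E\varphi+\delta),\qquad\omega_a^2\gg h^+.\tag{6.1}$$

The first is Zhang's formula for the Néron–Tate height of a curve; see [dJ, (1.3)]. The second is his formula for hyperelliptic curves [Zh, Cor. 1.3.3], in which a separating node in genus two contributes its thickness. The third is Yuan's theorem [Yu, Thm. 1.4].

Here $\varphi$ is the Zhang–Kawazumi invariant, which can be written as follows [Zh, §2.5]. Let $g_{\rm Ar}$ be the logarithm of Arakelov's Green function, and put $\mathcal E(\nu,\nu')=-\iint g_{\rm Ar}\,\nu\,\nu'$. Choose holomorphic forms $\omega_1,\omega_2$ such that the forms $\nu_{ab}=i\omega_a\wedge\bar\omega_b$ have integrals $\delta_{ab}$. Then
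$$\varphi=2\sum_{a,b}\mathcal E(\nu_{ab},\nu_{ba}).$$

**Proposition 6.1.** *In type III we have $\delta\ge\omega_a^2$.*

*Proof.* The triple intersection $\bar{\mathcal L}^2\cdot\bar\Theta$ vanishes, because $[2]^*$ multiplies it both by $4^3$ and by $2^4$.

Compute this intersection using the section of $\Theta$ with divisor $j(C)$. On the abelian scheme, its divisor is the closure of $j(C)$ plus whole fibres. At infinity, $c_1(\bar{\mathcal L})^2$ is $(\mathcal L\cdot\mathcal L)$ times Haar measure. So $(j^*\bar{\mathcal L})^2$ equals $(\mathcal L\cdot\mathcal L)$ times a constant independent of $\mathcal L$. Taking $\mathcal L=\Theta$ determines the constant:
$$(j^*\bar{\mathcal L})^2=\tfrac14\omega_a^2\,(\mathcal L\cdot\mathcal L).$$

Suppose $\mathcal L\cdot\Theta=0$, and let $\nu$ be the curvature of $j^*\bar{\mathcal L}$. Replacing the metrics of $j^*\bar{\mathcal L}$ by flat ones increases its self-intersection by $\mathbb E\,\mathcal E(\nu,\nu)$. The result is at most $0$, by the Faltings–Hriljac Hodge index theorem. Thus
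$$\mathbb E\,\mathcal E(\nu,\nu)\le-\tfrac14\omega_a^2(\mathcal L\cdot\mathcal L).$$
This inequality of quadratic forms extends to real classes.

In type III, the Néron–Severi group has rank four. Choose an orthogonal basis $\mathcal L_1,\mathcal L_2,\mathcal L_3$ of $\Theta^\perp\otimes\mathbb R$ with $\mathcal L_i^2=-2$, and let $\nu_i$ be the corresponding curvatures.

At each complex embedding, this space is the space of traceless hermitian $2\times2$ matrices, with intersection form $2\det$. The sum $\sum_i\mathcal E(\nu_i,\nu_i)$ does not depend on the choice of such a basis, so we may compute it with the Pauli matrices. The identity matrix gives a multiple of Arakelov's measure, which lies in the kernel of $\mathcal E$. Hence
$$\sum_i\mathcal E(\nu_i,\nu_i)=2\sum_{a,b}\mathcal E(\nu_{ab},\nu_{ba})=\varphi .$$
It follows that $\mathbb E\varphi\le\frac32\omega_a^2$. By (6.1), $\delta=\frac52\omega_a^2-\mathbb E\varphi\ge\omega_a^2$. ∎

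## 7. Proofs of the main theorems

For an elliptic curve $B$, let $y(B)$ be the imaginary part of its reduced period. If $B$ has CM, it has good reduction everywhere, so
$$12h(B)=\mathbb E\big(2\pi y(B)-6\log y(B)\big)+O(1).\tag{7.1}$$

### Proof of Theorem B

Part 1 follows from Proposition 3.1.

For part 2, suppose $t_p\ge n\ge2$. The stable curve modulo $p^n$ then consists of two elliptic curves glued along a section. So $\mathcal A_n$ is a polarized product. Let $e$ be the projector onto one factor, so that $2e-1$ is a special involution.

If this involution lay in $\operatorname{End}(A)$, then so would $e$, by (4.1). This is impossible for the Jacobian of a smooth curve. Hence $t_p\log p\le m_p+2\log p$, and part 2 follows from Propositions 4.1 and 3.1.

In type III, parts 3 and 4 follow from Proposition 6.1 and (6.1). It remains to prove part 3 in types I and II.

Only finitely many curves have bounded $\Delta$, by the theorems of Jordan–Zassenhaus, Narasimhan–Nori and Torelli. So we may let $\Delta\to\infty$.

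Let $Z=\left(\begin{smallmatrix}z_1&z_3\\z_3&z_2\end{smallmatrix}\right)$ be a Siegel reduced period matrix, and put $y_i=\operatorname{Im}z_i$. The Petersson norm $\|\chi_{10}\|=(\det\operatorname{Im}Z)^5|\chi_{10}(Z)|$ is bounded above. We use the following two facts [HP, §§4–5], the first of which is the relation $10\lambda=\delta_0+2\delta_1$ on $\overline{\mathcal M}_2$:
$$10h=2\delta-\mathbb E\log\|\chi_{10}\|+O(1),\qquad|\chi_{10}(Z)|\gg\min(1,|z_3|)^2e^{-2\pi(y_1+y_2-y_3)}.$$

Let $\operatorname{diag}(1,-1)$ act on both summands of $M=\mathbb Z^2\oplus Z\mathbb Z^2$. This is a special involution $\lambda$, with $|\lambda_-|=2|z_3|(\det\operatorname{Im}Z)^{-1/2}\ne0$. So $\log^+(1/|z_3|)\le m_\infty+O(1)$. Proposition 4.1 now gives
$$-O(1)\le10h-2\delta\le2\pi\,\mathbb E(y_1+y_2-y_3)+O(\log H).\tag{7.2}$$

The Hodge norm on $\mathbb Z^2\subset M$ has matrix $(\operatorname{Im}Z)^{-1}$. For $x=(1,0)$, $(0,1)$ and $(1,1)$, the quantity $|x|^{-2}$ is at least $y_1-y_3$, $y_2-y_3$ and $y_3$ respectively. So $y_1+y_2-y_3$ is at most the sum of $|x|^{-2}$ over these three vectors.

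In type I, all three vectors are generating. Propositions 5.1 and 3.1 then turn (7.2) into $\delta=(5+o(1))h$.

In type II, let $B_1,B_2\subset A$ be the two elliptic subcurves. They have a common degree $n\ge2$, and $B_1\times B_2\to A$ has degree $n^2$. Hence $h(B_1)+h(B_2)\le h+\log n$.

A non-generating vector lies in some $H_1(B_i,\mathbb Z)$. On this lattice, $|x|^2/n$ is a form of determinant $1$ and minimum $1/y(B_i)$. Our three vectors are pairwise independent, so at most one of those lying in $H_1(B_i,\mathbb Z)$ has $|x|^2<n$. Therefore
$$y_1+y_2-y_3\le3y^\circ+\frac{y(B_1)+y(B_2)}n+O(1).$$
By (7.1), $2\pi\mathbb E\,y(B_i)\le13h(B_i)+O(1)$. The right side of (7.2) is thus at most $\frac{13}2h+o(h)$, and $\delta\ge(\frac74-o(1))h$. ∎

### Proof of Theorem A

Put $N=N(C)$. By parts 2 and 3 of Theorem B,
$$h^+\ll\log h^++\sum_{p\mid N}(\log p+\log h^+).\tag{7.3}$$
The primes $p\le\sqrt{h^+}$ contribute $O(\sqrt{h^+}\log h^+)$. The other primes satisfy $\log h^+\le2\log p$, so they contribute $O(\log N)$. Hence $h^+\ll\log2N$.

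Part 1 of Theorem B then gives $\log\Delta\ll\log2N$. As noted above, only finitely many curves have bounded $\Delta$. ∎

### Proof of Theorem C

Take $A=B_1\times B_2$ with $j(B_i)=j_i$ and the product polarization. Then $\Delta\ge\max|d_i|$.

An isomorphism $\gamma$ between the reductions of $B_1$ and $B_2$, or between their oriented period lattices, gives a special involution $\left(\begin{smallmatrix}0&\gamma^{-1}\\\gamma&0\end{smallmatrix}\right)$. Since $j_1\ne j_2$, this involution is not an endomorphism of $A$.

Over a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field, Gross and Zagier [GZ, Prop. 2.3] proved that
$$\operatorname{ord}_\pi(j_1-j_2)=\tfrac12\sum_{n\ge1}\#\operatorname{Isom}(B_1\bmod\pi^n,\ B_2\bmod\pi^n).$$
Each of these sets has at most $24$ elements. Hence $v_p(j_1-j_2)\log p\le12(m_p+\log p)$.

Let $\varrho$ be the hyperbolic distance between the two points on the modular curve. The $q$-expansion of $j$, together with the fact that $j$ has ramification at most $3$, gives
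$$\log|j_1-j_2|\ge2\pi\max_iy(B_i)-3\log^+(1/\varrho)-O(1).$$
The lattice isomorphism realizing the distance $\varrho$ has antilinear part of size $\asymp\sinh(\varrho/2)$. So $\log^+(1/\varrho)\le m_\infty+O(1)$.

The product formula and (7.1) now give
$$6h\le O(1)+3\,\mathbb E\,m_\infty+12\sum_{p\mid N}(\mathbb E\,m_p+\log p).$$
Propositions 3.1 and 4.1 yield (7.3), and hence $\log\Delta\ll\log2N$. This proof uses only §§2–4, where every constant is effective. In particular, it does not use Siegel's lower bound for $L(1)$. ∎
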